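\documentclass[letterpaper,11pt]{article}
\usepackage{amssymb,amsmath,amsthm,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\expec}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\opt}{\mathrm{OPT}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\peel}{\textup{DkS-Peel}}
\newcommand{\zoom}{\textup{DkS-Zoom}}

\begin{document}

\title{Amplifying Log-Density Gaps -- an $O(n^{1/4})$ Approximation\\
for Densest $k$-Subgraph in Time $n^{O(\log\log n)}$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Densest $k$-Subgraph problem asks for $k$ vertices of an $n$-vertex graph that span as many edges as possible. Since 2010 the best approximation algorithm has been that of Bhaskara, Charikar, Chlamt\'a\v{c}, Feige and Vijayaraghavan, which attains ratio $O(n^{1/4+\eps})$ in time $n^{O(1/\eps)}$ and ratio $O(n^{1/4})$ in time $n^{O(\log n)}$.

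We make the exponent of the running time exponentially smaller. Our algorithm is deterministic and attains ratio $O(n^{1/4+\eps})$ in time $n^{O(\log(1/\eps))}$, and hence ratio $O(n^{1/4})$ in time $n^{O(\log\log n)}$. For all $k\le\sqrt n$ it attains ratio $O(n^{1/4})$ in a fixed polynomial time.

The algorithm guesses two vertices, restricts the graph to the endpoints of walks of a suitable length from them, and recurses. From the third level on, each level squares the advantage that the optimal subgraph has over the log-density threshold.

The same analysis gives an $O(r)$-approximation in time $n^{O(n/r^4+\log\log n)}$ for every $1\le r\le n^{1/4}$. In particular, ratio $O(n^{1/4-\eta})$ takes time $2^{O(n^{4\eta}\log n)}$, where the earlier bound was $2^{n^{24\eta}}$.
\end{abstract}

\section{Introduction}

An instance of Densest $k$-Subgraph (DkS) consists of a graph $G$ on $n$ vertices and an integer $k$. The task is to choose $k$ vertices that induce the largest number of edges. The known algorithms and hardness results for this problem are far apart.

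On the hardness side, Feige~\cite{Fei02} and Khot~\cite{Kho06} excluded a PTAS under an average-case assumption and a subexponential-time assumption, respectively. Manurangsi~\cite{Man17} excluded almost-polynomial ratios under exponential-time hypotheses. Recent preprints report NP-hardness for some constant ratio; see~\cite{Ras26}.

On the algorithmic side, the ratio $\tilde O(n^{0.3885})$ of Kortsarz and Peleg~\cite{KP93} was brought below $n^{1/3}$ by Feige, Kortsarz and Peleg~\cite{FKP01}. Bhaskara et al.~\cite{BCCFV10} then obtained ratio $O(n^{1/4+\eps})$ in time $n^{O(1/\eps)}$, and ratio $O(n^{1/4})$ in time $n^{O(\log n)}$. To our knowledge these bounds have not been improved since. Their method compares the \emph{log-density} of $G$ with that of its densest $k$-subgraph, where a graph with $m$ vertices and average degree $m^\alpha$ has log-density $\alpha$. It has been applied to several other problems (e.g.~\cite{CDK12,CDM17}).

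The exponent $1/4$ is conjectured to be the best possible in polynomial time. Matching integrality gaps are known for the Sherali--Adams hierarchy~\cite{CM18}, and Jones, Potechin, Rajendran and Xu~\cite{JPRX23} proved a gap of $n^{1/4-\eta}$, for every fixed $\eta>0$, against Sum-of-Squares relaxations of polynomial degree. These results do not say how much time is needed to \emph{reach} $n^{1/4}$. The algorithm of~\cite{BCCFV10} guesses all the leaves of a tree (a caterpillar), and may need $\Theta(\log n)$ leaves for this purpose. Its authors ask whether the dependence of the running time on the number of leaves can be avoided.

\subsection{Our results}

We show that exponentially fewer guesses are enough. All algorithms below are deterministic, and all constants hidden by $O(\cdot)$ are absolute.

\begin{theorem}\label{thm:intro-main}
For every $0<\eps\le 1/2$, which may depend on $n$, DkS has an $O(n^{1/4+\eps})$-approximation algorithm with running time $n^{O(\log(1/\eps))}$. In particular, it has an $O(n^{1/4})$-approximation algorithm with running time $n^{O(\log\log n)}$.
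\end{theorem}

Thus time $n^c$ now buys the exponent $1/4+2^{-\Omega(c)}$, in place of $1/4+O(1/c)$. For $k=n^\theta\ge 2n^{1/4}$ we prove the sharper ratio $O(n^{\theta(1-\theta)+\eps})$. Guessing more vertices takes us below $n^{1/4}$.

\begin{theorem}\label{thm:intro-tradeoff}
For every $1\le r\le n^{1/4}$, DkS has an $O(r)$-approximation algorithm with running time $n^{O(n/r^4+\log\log n)}$.
\end{theorem}

So the ratio is already $o(n^{1/4})$ in time $n^{O(\log\log n)}$. For fixed $\eta>0$, ratio $O(n^{1/4-\eta})$ takes time $2^{O(n^{4\eta}\log n)}$. The corresponding result of~\cite[Theorem~5.1]{BCCFV10} is a randomized algorithm with ratio $\tilde O(n^{1/4-\eta})$ and running time $O(2^{n^{24\eta}})$.\footnote{Their Theorem~5.2 gives a finer bound in terms of $k$. For $k=\sqrt n$ and small $\eta$, it has about $8\eta$ in place of $24\eta$. Numbering refers to the arXiv version.}

When $k\le\sqrt n$, a bounded number of guesses is enough.

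\begin{theorem}\label{thm:intro-poly}
There is a polynomial-time $O(n^{1/4})$-approximation algorithm for DkS on the instances with $k\le\sqrt n$.
\end{theorem}

The analysis in~\cite{BCCFV10} gives this ratio in polynomial time when $\log_n k$ is bounded away from $1/2$, but the degree of the polynomial is unbounded as $\log_nk\to1/2$.

We do not lower the exponent $1/4$ in polynomial time. Nor do we obtain ratio $O(n^{1/4})$ in polynomial time for every $k$: the range $\sqrt n<k\le n^{1/2+o(1)}$ remains open.

\paragraph*{Outline of techniques.}
The caterpillar algorithm maintains a set of vertices in a fixed graph, and uses each guessed vertex once, to cut this set down. Our algorithm maintains a \emph{subgraph}. It guesses two roots, follows walks of length $q$ from them, and recurses on the subgraph induced by the endpoints. Walks at the next level stay inside this subgraph, so each of their steps benefits from all earlier guesses. As a result, if the optimum exceeds the log-density threshold by a factor $\Lambda$, then after $h$ levels it does so by about $\Lambda^{q_0q_1\cdots q_{h-1}}$. This factor can never exceed $O(n)$, and all but two of the walk lengths $q_i$ are at least $2$. For $\Lambda=n^\eps$, a dense subgraph must therefore turn up within $O(\log(1/\eps))$ levels.

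Several ingredients come from earlier work. From~\cite{BCCFV10} we take the log-density threshold, the principle that a small set either expands inside the optimum or reveals a dense subgraph, and the use of clusters of guessed vertices to trade time for ratio. Discarding high-degree vertices, counting walks, and examining the subgraph between the neighborhoods of two vertices all appear in~\cite{FKP01}. Our local test is a weighted form of greedy peeling~\cite{AITT00,Cha00}, and our averaging over random roots is in the spirit of dependent random choice~\cite{FS11}. What is new is the recursion, together with the proof that it amplifies the gap in every graph.

\subsection{Organization of paper}

Section~\ref{sec:notation} fixes notation and states a standard reduction. Section~\ref{sec:random} explains the recursion informally on planted random graphs. Section~\ref{sec:main} gives the algorithm and its analysis, and proves Theorem~\ref{thm:intro-main}. Theorems~\ref{thm:intro-tradeoff} and~\ref{thm:intro-poly} are derived in Sections~\ref{sec:tradeoff} and~\ref{sec:poly}. The appendices prove the reduction and the bound on the running time. The proofs rely on no outside results.

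\section{Notation and some simplifications}\label{sec:notation}

The input graph $G=(V,E)$ is simple and unweighted, with $n\ge4$ vertices and adjacency matrix $A$, and $2\le k\le n$. We write $e(X)$ for the number of edges inside $X\subseteq V$. We let $H$ be a set of $k$ vertices that maximizes $e(H)$, and put $\opt=e(H)$. Logarithms are to base $2$ unless a base is shown.

The algorithm receives an integer $2\le\tau\le n$, which is the density it aims for.

\begin{definition}
A nonempty set $X\subseteq V$ is \emph{$\tau$-dense} if $|X|\le 2k$ and $e(X)\ge\tau|X|/16$. For $R=R(n,k)\ge1$, an \emph{$R$-finder} is a procedure that, given $(G,k,\tau)$, either outputs a $\tau$-dense set or fails, and that never fails when $\opt\ge R\tau k$.
\end{definition}

It is enough to construct a finder. This is standard (cf.~\cite[Lemma~A.2]{BCCFV10}), and Appendix~\ref{app:reduction} has a proof.

\begin{lemma}\label{lem:reduction}
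Given an $R$-finder, DkS can be approximated within a factor $256R$ using polynomially many calls to the finder and polynomial additional time.
\end{lemma}

We work with fractional vertex sets, which lets us avoid logarithmic losses. A \emph{weighting} is a vector in $[0,1]^V$. The \emph{mass} of a nonnegative vector $x$ is $|x|=\sum_vx(v)$. We write $x\circ y$ and $x\wedge y$ for the entrywise product and minimum, and we compare vectors entrywise. The indicator of a set $X$ is $\one_X$, and $\one=\one_V$. Degrees are measured in units of $\tau$:
\[
B=A/\tau,\qquad B(x,y)=x^{T}By .
\]

\begin{definition}
A weighting $s$ is \emph{light} if
\[
B(x,y)\le\tfrac12(|x|+|y|)\qquad\text{for all weightings $x\le s$ and all weightings $y$.}
\]
For $\delta,M>0$, a weighting $u$ \emph{carries} $(\delta,M)$ if some weighting $f\le u$ has $|f|\le M$ and $B(f,f)\ge\delta M$.
\end{definition}

Informally, $s$ is light if it contains no side of a dense bipartite subgraph, and $u$ carries $(\delta,M)$ if it contains a subgraph of size $M$ and average degree $\delta$.

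\section{Random graph models}\label{sec:random}

This section is motivation only. It treats every quantity as equal to its expectation and ignores lower-order factors. Nothing in it is used in the proofs.

Let $k=n^\theta$. Draw $G$ from $G(n,1/k)$ and plant in it a copy of $G(k,p)$ on a set $H$, where $p=\Lambda k^{-\theta}$. The host graph has degree $\Delta=n/k$ and log-density $1-\theta$. The planted graph has degree
\[
\delta=pk=\Lambda k^{1-\theta}=\Lambda\Delta^\theta=\Lambda n^{\theta(1-\theta)} .
\]
So $\Lambda$ is the factor by which the planted degree exceeds the log-density threshold, and the threshold is at most $n^{1/4}$.

Guess a root in $H$, and let $q$ be the least integer with $\Delta^q>k$. Walks of length $q$ from the root reach a set $W$ of about $\Delta^q$ vertices, of which about $\delta^q$ lie in $H$. In the subgraph induced on $W$, the host degree and the planted degree are
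\[
\Delta'=\Delta^q/k,\qquad \delta'=p\,\delta^q,\qquad\text{so that}\qquad
\frac{\delta'}{(\Delta')^\theta}=\Lambda\Bigl(\frac{\delta}{\Delta^\theta}\Bigr)^{q}.
\]
Since $1<\Delta'\le\Delta$, we can repeat this inside $W$. If $\Lambda=n^\eps$ and $q\ge2$, then after about $\log(1/\eps)$ rounds the formulas make the planted degree larger than the host degree, which is impossible. So at some earlier point the walks must have stopped expanding inside $H$. Before its last step, each walk is confined to a known set of at most $k$ vertices, and in such a set a dense subgraph is easy to find.

In an arbitrary graph three things can go wrong. The vertices of $H\cap W$ may have many more than $|W|/k$ neighbors in $W$. The walks inside $H$ may collide, so that $H\cap W$ is too small. Finally, $H\cap W$ may be large and still induce few edges. Lemmas~\ref{lem:trim}, \ref{lem:growth} and~\ref{lem:zoom} deal with these three problems in turn.

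\section{A recursive algorithm for arbitrary graphs}\label{sec:main}

\paragraph{Algorithm outline.}
Each call of the algorithm receives a weighting, which represents the current induced subgraph. A \emph{trim step} removes its high-degree vertices. A \emph{zoom step} then tries every choice of roots, and recurses on the endpoints of the walks from them. Both steps pass certain weightings of mass at most $k$ to a local test, which either finds a $\tau$-dense set or certifies that the weighting is light. We show that if $\opt$ is large, these weightings cannot all be light.

\subsection{The Algorithm}

We start with the local test. Its input is a weighting $s$ of mass at most $k$.

\begin{center}\fbox{\begin{minipage}{14cm}
\textbf{DkS-Peel$(s)$}
\begin{itemize}
\item Let $S=\supp(s)$ and $T=V$. As long as one of these rules applies, apply it:
 \begin{itemize}
 \item remove from $S$ a vertex $v$ with $(B\one_T)(v)\le 1/2$;
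 \item remove from $T$ a vertex $v$ with $(B(s\circ\one_S))(v)\le1/2$.
 \end{itemize}
\item If $S$ and $T$ are both empty, report that $s$ is light.
\item Otherwise let $m=\lceil|s\circ\one_S|\rceil$. Let $T'$ be any $\min\{m,|T|\}$ vertices of $T$, and let $S'$ be the $m$ vertices of $G$ with the most neighbors in $T'$. Output $S'\cup T'$.
\end{itemize}
\end{minipage}}\end{center}

\begin{claim}\label{clm:peel}
If $s$ is a weighting with $|s|\le k$, then $\peel(s)$ either outputs a $\tau$-dense set or correctly reports that $s$ is light.
\end{claim}
\begin{proof}
Suppose both sets become empty, and let $x\le s$ and $y$ be weightings. Charge each nonzero term $x(v)B_{vv'}y(v')$ of $B(x,y)$ to the earlier of two events: the removal of $v$ from $S$, and the removal of $v'$ from $T$. By the two rules, the first event is charged at most $x(v)/2$ in total, and the second at most $y(v')/2$. So $s$ is light.

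Otherwise both sets are nonempty at the end, since the rules empty either set once the other is empty. Let $s'=s\circ\one_S$. Any $v\in T$ gives $|s'|/\tau\ge(Bs')(v)>1/2$. Hence $|s'|>1$ and $m\le2|s'|$. Also $m\le k$. If $|T|\ge m$, then $B(s',\one_{T'})\ge m/2$, because the second rule does not apply. If $|T|<m$, then $T'=T$ and $B(s',\one_{T'})\ge|s'|/2\ge m/4$, because the first rule does not apply.

Among weightings $x$ of mass at most $m$, the vector $\one_{S'}$ maximizes $B(x,\one_{T'})$. Therefore $\one_{S'}^TA\one_{T'}\ge\tau m/4$. This expression counts each edge at most twice, so $e(S'\cup T')\ge\tau m/8$. Since $|S'\cup T'|\le2m\le2k$, the output is $\tau$-dense.
\end{proof}

The trim step bounds the maximum degree. The vertices it removes are few enough to be tested, and so their removal cannot destroy a dense subgraph without revealing one.

\begin{lemma}\label{lem:trim}
Let $\Delta\ge1$ and let $u$ be a weighting with $|u|\le k\Delta$. Put $X=\{v:(Bu)(v)>\Delta\}$ and $w=u\circ\one_{V\setminus X}$.
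\begin{enumerate}
\item[(a)] $(Bw)(v)\le\Delta$ for all $v\in\supp(w)$.
\item[(b)] If $u/\Delta$ is light, then $|X|\le k$.
\item[(c)] Suppose $\one_X$ is light and $u$ carries $(\delta,M)$ with $\delta\ge8$. Then there is a nonzero weighting $g\le w$ with $|g|\le M$ and $(Bg)(v)\ge\delta/4$ for all $v\in\supp(g)$. In particular, $\delta\le4\Delta$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (a) holds because $w\le u$ and $\supp(w)\cap X=\emptyset$. Part (b) follows from $|X|\le B(u/\Delta,\one_X)\le(k+|X|)/2$.

For (c), take $f\le u$ with $|f|\le M$ and $B(f,f)\ge\delta M$. Since $\one_X$ is light, $B(f\circ\one_X,f)\le M$. So $g=f\circ\one_{V\setminus X}$ satisfies $g\le w$ and
\[
B(g,g)\ge B(f,f)-2B(f\circ\one_X,f)\ge(\delta-2)M .
\]
As long as some $v\in\supp(g)$ has $(Bg)(v)<\delta/4$, set $g(v)=0$. This lowers $B(g,g)$ by $2g(v)(Bg)(v)\le\delta g(v)/2$. The total loss is at most $\delta M/2<(\delta-2)M$, so the final $g$ is nonzero. For $v\in\supp(g)$, part (a) gives $\delta/4\le(Bg)(v)\le\Delta$.
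\end{proof}

We turn to the zoom step. Fix a weighting $w$ and an integer $q\ge1$. For a multiset $J$ of vertices, with multiplicity vector $\chi_J$, define
\begin{equation}\label{eq:walk}
z^J_0=\chi_J,\qquad z^J_{t+1}=w\circ Bz^J_t .
\end{equation}
Thus $z_t^J$ is a weighted count of walks of length $t$ from $J$. Let $W$ be the diagonal matrix of $w$, and let $P=B(WB)^{q-1}$. The matrix $P$ is nonnegative and \emph{symmetric}, and $Bz^J_{q-1}=P\chi_J$. The algorithm will recurse on the weighting
\begin{equation}\label{eq:child}
w\wedge z^J_q=w\circ(\one\wedge P\chi_J).
\end{equation}

The next lemma shows that the walks reach much of any subgraph with large minimum degree. It is a fractional version of the analysis of backbone steps in~\cite[Lemma~4.2]{BCCFV10}.

\begin{lemma}\label{lem:growth}
Let $g\le w$ be a weighting with $(Bg)(v)\ge\gamma\ge2$ for all $v\in\supp(g)$. Let $J\subseteq\supp(g)$ be a set, and suppose $z^J_t\wedge\one$ is light for $0\le t<q$. Then
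\[
\sum_vg(v)\min\{1,(P\chi_J)(v)\}\ge|J|\,(\gamma/2)^q .
\]
\end{lemma}
\begin{proof}
Define $y_0=\one_J$ and $y_{t+1}=g\circ(\one\wedge By_t)$. By induction, $y_t\le z^J_t\wedge\one$ and $\supp(y_t)\subseteq\supp(g)$. Fix $t<q$, and let $g'$ be the restriction of $g$ to $\{v:(By_t)(v)>1\}$. By lightness,
\[
|g'|\le B(y_t,g')\le\tfrac12(|y_t|+|g'|).
\]
This gives $|g'|\le|y_t|$, and then $B(y_t,g')\le|y_t|$. Hence
\[
|y_{t+1}|\ge B(y_t,g-g')\ge\gamma|y_t|-|y_t|\ge(\gamma/2)|y_t| .
\]
So $|y_q|\ge|J|(\gamma/2)^q$. The lemma follows since $y_q\le g\circ(\one\wedge Bz^J_{q-1})=g\circ(\one\wedge P\chi_J)$.
\end{proof}

We now come to the central step, which shows that for some roots the part of $g$ that is reached has, up to a constant, the same edge density as $g$. Because $P$ is symmetric, Lemma~\ref{lem:growth} also says that \emph{every} vertex of $g$ is reached from many roots. Two independent groups of random roots therefore capture each edge with the probability one would expect in a random graph.

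\begin{lemma}\label{lem:zoom}
Let $g\le w$ be a nonzero weighting with $|g|\le M$ and $(Bg)(v)\ge\gamma\ge2$ for all $v\in\supp(g)$. Let $c\ge1$ be an integer. Suppose $z_t^J\wedge\one$ is light for every nonempty set $J\subseteq\supp(w)$ with $|J|\le c$ and every $0\le t<q$. Then for some multiset $J$ of $2c$ vertices of $\supp(w)$, the weighting $w\wedge z^J_q$ carries $(\delta',M')$, where
\[
M'=\frac c2\Bigl(\frac\gamma2\Bigr)^q,\qquad\frac{\delta'}{M'}=\frac{\gamma}{8M}.
\]
\end{lemma}
\begin{proof}
Write $a=(\gamma/2)^q$, so that $M'=ca/2$. We first show that
\begin{equation}\label{eq:room}
|g|\ge ca .
\end{equation}
If $\supp(g)$ had at most $c$ vertices, its indicator would be light, by the hypothesis with $t=0$. Then $\gamma|g|\le B(g,g)\le|g|$, which is false. So $\supp(g)$ contains a set of $c$ vertices, and Lemma~\ref{lem:growth} applied to this set gives~\eqref{eq:room}.

Draw roots $j_1,\dots,j_c$ independently from the distribution $g/|g|$. For $v\in\supp(g)$ let
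\[
\phi(v)=1-\prod_{b=1}^c\bigl(1-\min\{1,P_{vj_b}\}\bigr)\ \le\ \min\Bigl\{1,\sum_{b=1}^cP_{vj_b}\Bigr\}.
\]
By the symmetry of $P$, and Lemma~\ref{lem:growth} for the set $\{v\}$,
\[
\expec\min\{1,P_{vj_b}\}=\frac1{|g|}\sum_jg(j)\min\{1,P_{jv}\}\ge\frac a{|g|}.
\]
Using independence, \eqref{eq:room}, and $1-e^{-x}\ge x/2$ for $0\le x\le1$, we get
\[
\expec\,\phi(v)\ge1-e^{-ca/|g|}\ge\frac{M'}{|g|}.
\]
Define a random weighting $f_1$, which vanishes outside $\supp(g)$, by
\[
f_1(v)=g(v)\,\phi(v)\cdot\frac{M'/|g|}{\expec\,\phi(v)} .
\]
Then $f_1(v)\le g(v)\phi(v)$ and $\expec f_1=(M'/|g|)\,g$. In particular, $\expec|f_1|=M'$.

Let $f_2$ be an independent copy of $f_1$, built from $c$ further roots, and let $J$ be the multiset of all $2c$ roots. By~\eqref{eq:child}, both $f_1$ and $f_2$ are at most $w\wedge z_q^J$. Since they are independent and $B(g,g)\ge\gamma|g|$,
\[
\expec\,B(f_1,f_2)=\frac{(M')^2}{|g|^2}B(g,g)\ge\frac{\gamma(M')^2}{M}
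=\frac{\gamma}{4M}\,\expec\bigl[(M'+|f_1|)(M'+|f_2|)\bigr].
\]
Fix an outcome in which $B(f_1,f_2)\ge\frac\gamma{4M}(M'+|f_1|)(M'+|f_2|)$. For $b=1,2$ let
\[
\hat f_b=\frac{M'}{M'+|f_b|}\,f_b,\qquad\text{and put}\qquad f=\tfrac12(\hat f_1+\hat f_2).
\]
Then $f\le w\wedge z^J_q$ and $|f|\le M'$. Moreover, $B(f,f)\ge\frac12B(\hat f_1,\hat f_2)\ge\gamma(M')^2/(8M)=\delta'M'$.
\end{proof}

The randomness above belongs to the analysis only, since the algorithm tries all $J$.

\paragraph{Parameters.}
The algorithm has two integer parameters, a depth $h\ge2$ and a cluster size $1\le C\le n$. A reader interested only in Theorems~\ref{thm:intro-main} and~\ref{thm:intro-poly} may take $C=1$. Put $N=n/C$ and $K=k/C$. We assume that
\begin{equation}\label{eq:largeK}
K\ge2N^{1/4}.
\end{equation}
The other case is easy, and is treated in Corollary~\ref{cor:general}. Note that~\eqref{eq:largeK} and $N\ge K$ imply $N>1$, and hence $k\ge2C$.

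Let $C_i=\lceil C/2^i\rceil$ and $\Delta_0=n/k$. For $i=0,1,\dots$, as long as $i<h$ and $\Delta_i\ge2$, define
\[
q_i=\min\{q\in\mathbb Z_{\ge1}:\ 2C_i\Delta_i^{q}>k\},\qquad\Delta_{i+1}=2C_i\Delta_i^{q_i}/k .
\]
Let $\ell$ be the index at which this stops, so that $\ell=h$ or $\Delta_\ell<2$.

\begin{claim}\label{clm:params}
For $0\le i<\ell$ we have $2C_i\Delta_i^{q_i-1}\le k$, $\ 1<\Delta_{i+1}\le\Delta_i$, and $q_i\le\log k$. The sequence $(q_i)$ is nondecreasing, and $q_i\ge2$ for $2\le i<\ell$.
\end{claim}
\begin{proof}
The first bound follows from the minimality of $q_i$, or from $2C_i\le k$ when $q_i=1$. It implies $\Delta_{i+1}\le\Delta_i$ and $2^{q_i}\le k$, while $\Delta_{i+1}>1$ by the choice of $q_i$. Since $C_i$ and $\Delta_i$ do not increase, $q_i$ does not decrease. If $q_0=q_1=q_2=1$, then $\Delta_3\le(2/K)^3\Delta_0=8N/K^4\le1/2$ by~\eqref{eq:largeK}, which contradicts $\Delta_3>1$.
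\end{proof}

The algorithm is the call $\zoom_{C,h}(\one,0)$ to the procedure below. As soon as any call to $\peel$ outputs a set, the whole algorithm stops and outputs that set. If this never happens, the algorithm fails.

\begin{center}\fbox{\begin{minipage}{14cm}
\textbf{DkS-Zoom$_{C,h}(u,i)$}
\begin{itemize}
\item \textbf{Trim step.} Run $\peel(u/\Delta_i)$. Let $X=\{v:(Bu)(v)>\Delta_i\}$ and run $\peel(\one_X)$. Let $w=u\circ\one_{V\setminus X}$.
\item If $i=\ell$, return.
\item \textbf{Zoom step.} For every nonempty multiset $J$ of at most $2C_i$ vertices of $\supp(w)$:
 \begin{itemize}
 \item compute $z_0^J,\dots,z^J_{q_i}$ by~\eqref{eq:walk};
 \item run $\peel(z^J_t\wedge\one)$ for $t=0,\dots,q_i-1$;
 \item call $\zoom_{C,h}(w\wedge z^J_{q_i},\,i+1)$.
 \end{itemize}
\end{itemize}
\end{minipage}}\end{center}

\begin{claim}\label{clm:legal}
Every call at level $i$ receives a weighting of mass at most $k\Delta_i$. Every call to $\peel$ receives a weighting of mass at most $k$.
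\end{claim}
\begin{proof}
At level $0$ we have $|\one|=n=k\Delta_0$. Consider a call at level $i$ with $|u|\le k\Delta_i$. Since $\Delta_i\ge1$, the vector $u/\Delta_i$ is a weighting of mass at most $k$. If the algorithm continues past this test, then $|X|\le k$ by Claim~\ref{clm:peel} and Lemma~\ref{lem:trim}(b).

Each $z_t^J$ is supported in $\supp(w)$, so Lemma~\ref{lem:trim}(a) gives $|z^J_{t+1}|=B(z^J_t,w)\le\Delta_i|z_t^J|$. Thus $|z^J_t|\le2C_i\Delta_i^t$. This bound is at most $k$ for $t<q_i$, by Claim~\ref{clm:params}, and equals $k\Delta_{i+1}$ for $t=q_i$.
\end{proof}

In particular, any output of the algorithm is $\tau$-dense. A branch of the recursion guesses at most $\sum_{i<h}2C_i\le4C+2h$ vertices, and the running time is $n^{O(C+h)}$. Appendix~\ref{app:time} verifies this, including the cost of exact arithmetic.

\subsection{Performance guarantee}

Define $\theta\in(0,1]$ by $K=N^\theta$, and let $Q_i=q_0q_1\cdots q_{i-1}$, with $Q_0=1$. All three results in the introduction follow from the next theorem. We have not tried to optimize its constant.

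\begin{theorem}\label{thm:main}
Assume~\eqref{eq:largeK}, and suppose that $\opt\ge2^{22+\mu}N^{\theta(1-\theta)}\,\tau k$ for some $\mu\ge0$. If $\zoom_{C,h}(\one,0)$ fails, then $\ell=h$ and
\[
\mu\,Q_h<\log n .
\]
\end{theorem}

\noindent\textbf{Notation.} Let $\Lambda=2^{22+\mu}$, and note that $N^{\theta(1-\theta)}=\Delta_0^\theta=K^{1-\theta}$. Put $\delta_0=\Lambda\Delta_0^\theta$ and $M_0=k$. For $0\le i<\ell$ define $M_{i+1}$ and $\delta_{i+1}$ by
\begin{equation}\label{eq:recurrence}
M_{i+1}=\frac{C_i}2\Bigl(\frac{\delta_i}8\Bigr)^{q_i},\qquad
\frac{\delta_{i+1}}{M_{i+1}}=\frac1{32}\cdot\frac{\delta_i}{M_i}.
\end{equation}
Finally, let $\lambda_i=\log(\delta_i/\Delta_i^\theta)$. This measures the gap above the log-density threshold at level $i$.

The main technical lemma says that the gap grows as it did in Section~\ref{sec:random}.

\begin{lemma}\label{lem:main}
Under the hypotheses of Theorem~\ref{thm:main}, suppose the algorithm fails. Then for every $0\le i\le\ell$:
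\begin{enumerate}
\item[(a)] $\lambda_i\ge\mu Q_i+6i+22$;
\item[(b)] some call at level $i$ receives a weighting that carries $(\delta_i,M_i)$.
\end{enumerate}
\end{lemma}

The theorem follows at once.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Since the algorithm fails, every weighting it tests is light. As $\Delta_\ell\ge1$, Lemma~\ref{lem:main}(a) gives $\delta_\ell\ge2^{\mu Q_\ell+22}$. Lemma~\ref{lem:trim}(c), applied to the call given by Lemma~\ref{lem:main}(b), gives $\delta_\ell\le4\Delta_\ell$. Therefore
\[
2^{\mu Q_\ell+20}\le\Delta_\ell\le\Delta_0\le n .
\]
In particular $\Delta_\ell\ge2$, so $\ell=h$, and $\mu Q_h<\log n$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:main}]
We prove (a) by induction, starting from $\lambda_0=\mu+22$. Since $\delta_0/M_0=\Lambda/(CK^\theta)$, the recurrence~\eqref{eq:recurrence} and the bound $C_i/C\ge2^{-i}$ give
\[
\delta_{i+1}=\frac{\Lambda}{32^{i+1}CK^\theta}\cdot\frac{C_i}{2}\Bigl(\frac{\delta_i}8\Bigr)^{q_i}
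\ge\frac{\Lambda}{2^{6i+6}K^\theta}\Bigl(\frac{\delta_i}8\Bigr)^{q_i}.
\]
On the other hand, $C_i\le C$ and $\theta\le1$ give $\Delta_{i+1}^\theta\le2\Delta_i^{\theta q_i}/K^\theta$. Dividing and taking logarithms,
\begin{align*}
\lambda_{i+1}&\ge\log\Lambda-6i-7+q_i(\lambda_i-3)\\
&\ge\mu Q_{i+1}+15-6i+q_i(6i+19)&&\text{inductive hypothesis, and $\log\Lambda\ge22$.}
\end{align*}
If $q_i\ge2$, this is at least $\mu Q_{i+1}+6i+53$. If $q_i=1$, it equals $\mu Q_{i+1}+34$, and $i\le1$ by Claim~\ref{clm:params}. In both cases $\lambda_{i+1}\ge\mu Q_{i+1}+6(i+1)+22$.

We also prove (b) by induction. The weighting $\one$ carries $(\delta_0,k)$, because $B(\one_H,\one_H)=2\,\opt/\tau\ge\delta_0k$. Suppose a call at level $i<\ell$ receives a weighting that carries $(\delta_i,M_i)$. By (a) and $\Delta_i\ge1$, we have $\delta_i\ge8$. Since the algorithm fails, all the weightings tested by this call are light, by Claims~\ref{clm:peel} and~\ref{clm:legal}.

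Lemma~\ref{lem:trim}(c) now provides a weighting $g\le w$ to which Lemma~\ref{lem:zoom} applies, with $\gamma=\delta_i/4$, $M=M_i$, $c=C_i$ and $q=q_i$. The resulting pair $(\delta',M')$ is exactly $(\delta_{i+1},M_{i+1})$. The multiset $J$ given by that lemma is among those tried in the zoom step, so one of the recursive calls receives a weighting that carries this pair.
\end{proof}

It remains to choose the depth.

\begin{corollary}\label{cor:general}
For every integer $1\le C\le n$ and every $0<\eps\le1/2$, DkS can be approximated within $O\bigl((n/C)^{1/4}n^\eps\bigr)$ in time $n^{O(C+\log(1/\eps))}$. When~\eqref{eq:largeK} holds, the ratio is $O(N^{\theta(1-\theta)}n^\eps)$.
\end{corollary}
\begin{proof}
Suppose first that~\eqref{eq:largeK} holds. Take $h=2+\lceil\log(1/\eps)\rceil$ and $\mu=\eps\log n$. If $\ell=h$, then Claim~\ref{clm:params} gives $Q_h\ge2^{h-2}\ge1/\eps$, and so $\mu Q_h\ge\log n$. By Theorem~\ref{thm:main}, the algorithm is an $R$-finder for $R=2^{22}N^{\theta(1-\theta)}n^\eps$. Now apply Lemma~\ref{lem:reduction}, and note that $\theta(1-\theta)\le1/4$.

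Suppose next that $K<2N^{1/4}$. If $k\le C$, exhaustive search finds an optimal set in time $n^{O(C)}$. Otherwise run $\peel(\one_J)$ for every set $J$ of $C$ vertices. Suppose no set is output, and let $J$ consist of the $C$ vertices of highest degree in the subgraph induced on $H$. Since $\one_J$ is light,
\[
\frac Ck\cdot\frac{2\,\opt}{\tau}\le B(\one_J,\one_H)\le\frac{C+k}2\le k,
\]
so $\opt\le K\tau k/2$. This procedure is therefore a $K$-finder, and Lemma~\ref{lem:reduction} applies again.
\end{proof}

Taking $C=1$ proves Theorem~\ref{thm:intro-main}. Its second statement is the case $\eps=1/\log n$.

\section{An $O(r)$-approximation with mildly exponential run time}\label{sec:tradeoff}

\paragraph{Motivation.}
In the planted model of Section~\ref{sec:random}, using $C$ roots instead of one multiplies both $\Delta'$ and $\delta'$ by $C$. The recurrences become those of an instance with parameters $n/C$ and $k/C$, whose threshold is at most $(n/C)^{1/4}$. The deeper levels do not need full clusters. The gap grows doubly exponentially with the level, so it easily pays for halving the cluster size each time. This is why the cluster size and the depth are added, rather than multiplied, in the exponent of the running time.

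\begin{proof}[Proof of Theorem~\ref{thm:intro-tradeoff}]
Apply Corollary~\ref{cor:general} with $C=\lceil n/r^4\rceil$ and $\eps=1/\log n$. Then $(n/C)^{1/4}n^\eps\le2r$, and the running time is $n^{O(n/r^4+\log\log n)}$.
\end{proof}

For example, the ratio is $O((n/\log\log n)^{1/4})$ in time $n^{O(\log\log n)}$, and $O((n/\log n)^{1/4})$ in time $n^{O(\log n)}$.

\section{Reaching $n^{1/4}$ in polynomial time for $k\le\sqrt n$}\label{sec:poly}

So far we have used only the bound $q_i\ge2$. When $k$ is slightly below $\sqrt n$, the first zoom step produces a subgraph of very small degree. The later walks are then long, and they amplify the gap much faster. When $k$ is far below $\sqrt n$, the threshold $n^{\theta(1-\theta)}$ is far below $n^{1/4}$, so the gap is large from the start. Together these two effects cover the whole range.

\begin{proof}[Proof of Theorem~\ref{thm:intro-poly}]
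Take $C=1$. If $k<2n^{1/4}$, use the $K$-finder from the proof of Corollary~\ref{cor:general}. Otherwise~\eqref{eq:largeK} holds. Write $L=\log n$ and $\theta=1/2-\xi$ with $\xi\ge0$, and set
\[
h=10,\qquad\mu=1+\xi^2L .
\]
Then $2^{22+\mu}n^{\theta(1-\theta)}=2^{23}n^{1/4}$. We claim that $\zoom_{1,10}(\one,0)$, which runs in polynomial time, is a $2^{23}n^{1/4}$-finder. By Theorem~\ref{thm:main}, it is enough to show that $\mu Q_{10}\ge L$ whenever $\ell=10$.

Since $\Delta_0=n/k\ge k$, we have $q_0=1$ and $\Delta_1=2n/k^2=2n^{2\xi}$. By definition, $\Delta_1^{q_1}>k/2\ge n^{1/4}$. With Claim~\ref{clm:params}, this gives
\[
q_2\ge q_1>\frac{L}{4(1+2\xi L)} .
\]
Now $(1+2\xi L)^2\le2+8\xi^2L^2\le8\mu L$, and so $\mu q_1q_2>L/128$. Each of the seven numbers $q_3,\dots,q_9$ is at least $2$. Hence $\mu Q_{10}>L$, and Lemma~\ref{lem:reduction} completes the proof.
\end{proof}

For $k=n^{1/2+\xi}$ with $\xi>0$, Corollary~\ref{cor:general} with $C=1$ and $\eps=\xi^2$ gives ratio $O(n^{1/4})$ in time $n^{O(\log(1/\xi))}$. On this side of $\sqrt n$, for small $\xi$, the sequence $(q_i)$ can begin with a long run of $2$'s, and the argument above gains nothing. Whether ratio $O(n^{1/4})$ can be reached here in a fixed polynomial time is an open question.

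\appendix

\section{Simplifications}\label{app:reduction}

\begin{proof}[Proof of Lemma~\ref{lem:reduction}]
We build several candidates, pad each to exactly $k$ vertices, and return the best one.

The first candidate is the set of endpoints of any $\min\{|E|,\lfloor k/2\rfloor\}$ edges. It is either optimal or spans at least $k/3$ edges. This suffices when $\opt<4Rk$.

There is one more candidate for each $\tau\in\{2,\dots,n\}$. Start with $U=\emptyset$ and $G'=G$. While $|U|<k$, run the finder on $(G',k,\tau)$. If it fails, stop. If it outputs $X$, add $X$ to $U$ and delete from $G'$ all edges inside $X$. Each successful round deletes an edge, so there are at most $n^2$ rounds. If at the end $|U|>k$, repeatedly remove a vertex of minimum degree in $G[U]$ until $k$ vertices remain.

Assume $\opt\ge4Rk$, and consider $\tau=\lfloor\opt/(2Rk)\rfloor$. Then $2\le\tau\le n$ and $\tau\ge\opt/(4Rk)$.

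If the finder fails, then $H$ spans fewer than $R\tau k\le\opt/2$ edges of $G'$. All deleted edges lie inside $U$, so $e(U)\ge\opt/2$, and $|U|<k$.

Otherwise the loop ends with $k\le|U|<3k$. The rounds delete disjoint sets of edges, so $e(U)\ge\tau|U|/16$. Removing a vertex of minimum degree from an $m$-vertex graph keeps at least a fraction $1-2/m$ of its edges. The final $k$ vertices therefore span at least
\[
\frac{\tau|U|}{16}\cdot\frac{k(k-1)}{|U|(|U|-1)}\ge\frac{\tau k}{16}\cdot\frac{k-1}{3k-2}\ge\frac{\tau k}{64}\ge\frac{\opt}{256R}
\]
edges.
\end{proof}

\section{Bounding the running time}\label{app:time}

A call to $\zoom_{C,h}$ at level $i$ tries at most $(n+1)^{2C_i}$ multisets. Since $\sum_{i<h}C_i\le2C+h$, there are at most $(h+1)(n+1)^{4C+2h}$ calls in total. Each trim step, and each multiset tried, takes polynomially many arithmetic operations, because $q_i\le\log k$.

All arithmetic can be done exactly. The entries of an input at level $i$ are integer multiples of $\tau^{-b_i}$, where $b_0=0$ and $b_{i+1}=q_i(b_i+1)$. The entries of the vectors $z_t^J$ computed at that level are integer multiples of $\tau^{-b_{i+1}}$. Likewise, $\Delta_i$ is an integer multiple of $k^{-b'_i}$, where $b'_0=1$ and $b'_{i+1}=q_ib'_i+1$. By induction, $b_i+1$ and $b'_i$ are at most $(1+\log n)^i$. All numbers that occur have magnitude $n^{O(1)}$, so they can be written with $(1+\log n)^{O(h)}$ bits. The total running time is therefore $n^{O(C+h)}$.

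\end{document}
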